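\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\GG}{\mathbb G}
\newcommand{\cO}{\mathcal O}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}\newcommand{\cY}{\mathcal Y}\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\fX}{\mathfrak X}
\newcommand{\g}{\mathfrak g}\newcommand{\sS}{\mathsf S}\newcommand{\sfc}{\mathsf c}
\newcommand{\Sk}{\mathrm{Sk}}\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SO}{\mathrm{SO}}
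\newcommand{\OSp}{\mathrm{OSp}}\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}

\title{Skeins and Langlands duality in types $B$ and $C$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at generic quantum parameter, the $\Sp_{2n}$- and $\SO_{2n+1}$-skein modules of every closed oriented 3-manifold have the same dimension. This is the Langlands duality conjecture of Ben-Zvi, Gunningham, Jordan and Safronov for a dual pair whose Lie algebras differ when $n\geq3$. It implies the conjecture for all semisimple groups on integer homology spheres.

The proof passes through the supergroup $\OSp(1|2n)$. We show that skeins have poles of at most linear order at $q=1$. This lets us compute the skein module on a space of almost flat connections over a fine Heegaard diagram, where we construct a convergent Morita equivalence that removes the odd variables.
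\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The $G$-skein module $\Sk_G(M)$ of a closed oriented 3-manifold is spanned by ribbon graphs colored by representations of the quantum group of $G$, modulo the relations that hold in a ball. We always take the quantum parameter to be transcendental, so that the dimension does not depend on its value. Gunningham, Jordan and Vazirani \cite{GJV} computed this dimension for the three-torus and the groups $\mathrm{GL}_N$ and $\mathrm{SL}_N$, and asked what such dimensions mean in general.

Physics suggests that they are dimensions of state spaces in the Kapustin--Witten twist of four-dimensional gauge theory. Electric-magnetic duality then leads to the following prediction.

\begin{conjecture}[Ben-Zvi--Gunningham--Jordan--Safronov {\cite[Conjecture 1.1]{Jor}}]\label{conj}
For every semisimple group $G$ and every closed oriented 3-manifold $M$, we have $\dim\Sk_G(M)=\dim\Sk_{{}^LG}(M)$.
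\end{conjecture}

The evidence in \cite{Jor} consists of examples in type $A$, where the two sides are computed separately. In that type, dual groups share a Lie algebra. In types $B$ and $C$ they do not, and the two skein modules quantize different character varieties. Pei \cite{Pei} has argued on physical grounds that the equality often fails outside type $A$, with dual pairs of types $B$ and $C$ among the examples.

We state our results below, beginning with the applications and ending with the tools.

\subsection{Duality for symplectic and orthogonal groups}

\begin{theorem}\label{thm:main}
For every $n\geq1$ and every closed oriented 3-manifold $M$,
\[\dim\Sk_{\Sp_{2n}}(M)=\dim\Sk_{\SO_{2n+1}}(M).\]
\end{theorem}

\begin{corollary}\label{cor:main}
Let $M$ be a closed connected oriented 3-manifold.
\begin{enumerate}
\item If $H_1(M;\Z/2)=0$, the skein modules of $M$ for $\Sp_{2n}$, $\mathrm{PSp}_{2n}$, $\mathrm{Spin}_{2n+1}$ and $\SO_{2n+1}$ all have the same dimension.
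\item If $H_1(M;\Z)=0$, Conjecture \ref{conj} holds for $M$ and every semisimple group.
\end{enumerate}
\end{corollary}

\begin{remark}
We do not prove Conjecture \ref{conj} in full. In particular, we do not treat the pair $(\mathrm{Spin}_{2n+1},\mathrm{PSp}_{2n})$ when $H_1(M;\Z/2)\neq0$. The isomorphism behind Theorem \ref{thm:main} is defined over a field of Laurent series and depends on choices.
\end{remark}

\subsection{The orthosymplectic supergroup}
The quantum group of $\mathfrak{so}_{2n+1}$ near $q=-1$ is essentially that of $\mathfrak{osp}(1|2n)$ near $q=1$. This goes back to Zhang \cite{Zha}, and Mikhaylov and Witten \cite{MW} related it to electric-magnetic duality. The even part of $\mathfrak{osp}(1|2n)$ is $\mathfrak{sp}_{2n}$, so Theorem \ref{thm:main} reduces to the following statement.

\begin{theorem}\label{thm:super}
Let $G=\Sp_{2n}$, and let $G'$ be the identity component of $\OSp(1|2n)$. Then $\dim\Sk_{G'}(M)=\dim\Sk_G(M)$ for every closed oriented 3-manifold $M$.
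\end{theorem}

The odd variables in the skein algebra of a Heegaard surface generate a Clifford algebra. Near either handlebody, this Clifford algebra can be removed by a Morita equivalence, as in Penkov's comparison of $\mathcal D$-modules on a supermanifold and on its body \cite{Pen}. We must show that the two equivalences agree.

There are two difficulties. The first is topological: the equivalences differ by a flat line bundle, which comes from a gerbe of the kind familiar in deformation quantization \cite{PS}. The second is analytic: the equivalences are power series in $\hbar=2\log q$, while the skein module is not $\hbar$-adically complete. Completing it, as in \cite{GJS}, discards any part that is infinitely divisible by $\hbar$. We therefore need the power series to converge.

\subsection{Poles of skeins}
Convergence rests on the following estimate. Put $\cO=\C[[\hbar]]$, and write $V$ for the defining representation.

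\begin{theorem}\label{thm:poles}
Let $\GG$ be $G$ or $G'$. Let $H\subset M$ be a handlebody of a Heegaard splitting, with a complete system of meridian discs. There are a constant $c_H$ and a finitely generated $\cO$-submodule $S_0\subset\Sk_\GG(M)$ with the following property. If a ribbon graph in $H$ has coupons defined over $\cO$ and meets the discs in at most $j$ strands, all colored by $V$, then its class lies in $\hbar^{-c_Hj}S_0$.
\end{theorem}

In particular, these skein modules are finite-dimensional. The proof is an elimination argument in the tradition of Bernstein and Zeilberger. Related dimension counts give finiteness for the Kauffman bracket in \cite{BD,Bel}; see also \cite{JR}.

We use Theorem \ref{thm:poles} by subdividing $M$. Subdivision by a factor $k$ replaces $c_H$ by a multiple of $c_H/k$. On the other hand, the rate at which our power series acquire poles depends only on the local complexity of the Heegaard diagram, and this stays bounded. For large $k$, the series therefore converge on a region that supports the whole skein module.

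\subsection{Outline}
Section \ref{sec:prelim} collects the skein theory we need, and Section \ref{sec:poles} proves Theorem \ref{thm:poles}. Section \ref{sec:flat} expresses the skein module in terms of almost flat connections. Section \ref{sec:morita} constructs a Morita equivalence near each handlebody, and Section \ref{sec:glue} compares the two. Section \ref{sec:apps} proves the remaining statements of this introduction.

\section{Preliminaries on skein theory}\label{sec:prelim}

\begin{notation}
We may assume that $M$ is connected. Let $\cK=\C((\hbar))$, and write $O(Y)$ for the regular functions on $Y$. We identify $G'$ with $G\times\C^{0|2n}$ by $(g,\psi)\mapsto g\exp\psi$. Statements about $\GG$, with Lie (super)algebra $\g$, apply to both $G$ and $G'$. When the two are compared, a prime marks the object attached to $G'$.
\end{notation}

\subsection{Ribbon categories}
A representation of $G'$ will mean a finite-dimensional one on which $-1\in G$ acts as the parity operator. These form a semisimple category. For both groups the simple objects $V_\lambda$ are self-dual, are indexed by the dominant weights of type $C_n$, and occur in tensor powers of $V$.

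Let $\Omega$ be the Casimir tensor of $\mathfrak{osp}(1|2n)$, and let $r$ be the standard $r$-matrix, with $r+r_{21}=\Omega$. For $G$ we use the components of $\Omega$ and $r$ in $\mathfrak{sp}_{2n}^{\otimes2}$. Let $\cC_\GG$ be Drinfeld's ribbon category over $\cO$. Its objects are the representations, its morphisms are $\cO$-linear combinations of intertwiners, and its braiding is the flip times $e^{\hbar\Omega/2}$. It is equivalent to the category of representations of the Drinfeld--Jimbo quantization \cite{Dri,Gee}. In particular, a loop colored by $W$ and encircling a strand $V_\lambda$ acts by the (super)character
\begin{equation}\label{eq:loop}
\operatorname{ch}_W\bigl(e^{\hbar(\lambda+\rho)}\bigr).
\end{equation}
These characters span the Weyl group invariants. We write $\Sk_\GG(M)$ for the skein module of $\cC_\GG\otimes\cK$. No completion is taken.

\begin{proposition}\label{prop:BMW}
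We have $\dim\Sk_{G'}(M)=\dim\Sk_{\SO_{2n+1}}(M)$.
\end{proposition}

\begin{proof}
Normalize $\Omega$ so that, with $q=e^{\hbar/2}$, the braiding on $V\otimes V$ has eigenvalues $q,-q^{-1},q^{2n}$. For $U_p(\mathfrak{so}_{2n+1})$ the eigenvalues are $p,-p^{-1},p^{-2n}$. At the transcendental value $p=-q^{-1}$, both categories therefore receive a ribbon functor from the same Kauffman tangle category, the one with skein coefficient $q-q^{-1}$ and twist $q^{-2n}$.

Restrict these functors to objects with an even number of points. They are then full, by the first fundamental theorem of invariant theory (\cite{LZ} for $G'$) and Nakayama's lemma at the respective classical limits. Every simple object of either target is a summand of an even power of $V$. Both targets are semisimple, so each is the idempotent completion of the quotient of the even tangle category by its negligible morphisms. Hence they are equivalent as ribbon categories.
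\end{proof}

\subsection{Universal formulas}
A \textbf{diagram} is a tensor in $S(\g)^{\otimes k}$ obtained from $j$ copies of $r$ by grouping their $2j$ tensor factors into Lie words, called \textbf{legs}. We view it as a graph whose vertices are the legs and whose edges are the copies of $r$. A connected diagram with $j$ edges has at most $j+1$ legs, with equality for trees.

Call an element of $U(\g)^{\otimes k}[[\hbar]]$ \textbf{universal} if, under the PBW isomorphism, it equals $\exp\sum_{j\geq1}\hbar^j\theta_j$, where $\theta_j$ is a combination of connected diagrams with $j$ edges that does not depend on $\GG$. This says that the element is given by a universal formula in $r$ which is multiplicative under direct sums. The class is closed under products, inverses, coproducts, antipodes and multiplication of tensor factors. It contains the associator, braiding and duality data of $\cC_\GG$.

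The class also contains the Etingof--Kazhdan twist $J$, which makes the forgetful functor on $\cC_\GG$ monoidal \cite{EK,Gee}. Indeed, the formula for $J$ is universal, and is built from the associator and braiding by operations compatible with direct sums. Gauging by an exponential of the Casimir element changes the linear term of $J$ by any desired multiple of $\Omega$.

\subsection{Heegaard diagrams and internal skein algebras}
A \textbf{pointed diagram} consists of a splitting $M=H_1\cup_\Sigma H_2$, two systems of curves $\alpha_e$ and $\beta_e$ ($1\le e\le E$) bounding disjoint discs in $H_1$ and $H_2$ respectively, and a finite set of points on $\Sigma$. We require each component of the complement of either system to be planar and to contain exactly one point. Remove small discs around the points to obtain a surface $S$, and mark an interval, called a \textbf{gate}, on each boundary circle.

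Let $g_e$ be an arc between gates which crosses $\alpha_e$ once and no other $\alpha$-curve. Base $\alpha_e$ at a gate by following $g_e$. Then $(g_e,\alpha_e)_e$ is a spine of $S$. The $\beta$-curves give a second spine $(h_e,\beta_e)_e$.

Let $X$ be the (super)variety of $\GG$-local systems on $S$ trivialized at the gates. Each spine identifies $X$ with $\GG^{2E}$, and we use the same letters for arcs and their holonomies. Put
\[L_1=\{\alpha_e=1\text{ for all }e\}\cong\GG^E,\qquad L_2=\{\beta_e=1\text{ for all }e\}\cong\GG^E.\]
Let $\Phi_v$ be the boundary holonomy at the gate $v$. It is a product of terms $\alpha_e^{\pm1}$ and $g_e^{-1}\alpha_e^{\pm1}g_e$.

Form the internal skein algebra of $S$ and the internal skein modules of $H_1$ and $H_2$ \cite{BBJ,GJS}, and apply the forgetful functor with the twist $J$ at each gate. We obtain an associative $\cO$-algebra $A$, a left module $\cM_1$ and a right module $\cM_2$.

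\begin{lemma}\label{lem:gluing}
We have $(\cM_2\otimes_A\cM_1)\otimes\cK\cong\Sk_\GG(M)$.
\end{lemma}

\begin{proof}
This is the gluing theorem of \cite[\S4]{GJS}, whose argument allows several gates. The tensor product is the internal skein module of $M$ with one ball removed for each gate. A loop around a strand $V_\lambda$ ending on a boundary sphere can be contracted across that sphere. By \eqref{eq:loop}, only $\lambda=0$ survives over $\cK$. Finally, filling in the balls does not change the skein module.
\end{proof}

Drawing spin networks on the spine $(g_e,\alpha_e)$ identifies $A$ with $O(X)\otimes\cO$ and $\cM_1$ with $O(L_1)\otimes\cO$. The resulting star product is of the type studied in \cite{LS}.

\begin{lemma}\label{lem:formulas}
For a suitable linear term of $J$, the following hold, as do their analogues for $(h_e,\beta_e)$ and $\cM_2$.
\begin{enumerate}
\item The product $\star$ of $A$, and the action of $A$ on $\cM_1$, are given by a universal element acting through left- and right-invariant vector fields, followed by the classical product or action. In the action, every diagram has a leg on $A$.
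\item The identifications of $A$ given by the two spines differ by $1+\sum_{j\geq2}\hbar^jD_j$, where $D_j$ is a differential operator of order at most $2j$ with coefficients of degree at most $Cj$. Here $C$ depends only on $n$ and on the lengths of the words expressing each spine in terms of the other.
\item Modulo $\hbar^2$ we have $a\star b=ab+\frac\hbar2\{a,b\}$ for a Poisson bracket, and the bracket on $X'$ restricts to that on its body $X$. Modulo $\hbar^2$, the matrix $\alpha_e-1$ acts on $\cM_1$ as $\pm\hbar\sum_ax_a\xi^a_e$. Here $x_a,x^a$ are dual bases of $\g$, and $\xi_e^a$ is the invariant vector field of $x^a$ at the initial end of $g_e$.
\item The bracket is nondegenerate, in the odd as well as the even directions, on the open set $X^\circ\subset X$ where all $\Phi_v$ lie in a fixed small ball around $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Stack the two networks, push all crossings towards the gates, and merge parallel strands. For the action, also pull the loops $\alpha_e$ off into the gates. This inserts $J$ and the values of parenthesized tangles at the ends of strands, where $U(\g)$ acts on matrix coefficients by invariant vector fields. The empty skein acts as the identity, so the diagrams with no leg on $A$ cancel.

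(2) Redrawing a network on the other spine is a planar operation. It involves only associators and duality maps, which have no linear term in $\hbar$. The insertions now occur between the letters of a word, and moving them to its end conjugates them by subwords.

(3) Each crossing contributes $\pm\hbar\Omega/2$. So the first-order term of $\star$ is $\frac12(I+\sum_v\tilde r_v)$, where $I$ is the intersection pairing with the ends of $a$ pushed to the left of those of $b$, and $\tilde r_v$ is twice the linear term of $J$ acting at $v$. The symmetric part of $I$ is a multiple of $\sum_v\Omega_v$, and we choose $J$ to cancel it. Odd vector fields applied to even functions vanish on the body, which gives the compatibility of brackets. The loop $\alpha_e$ is contractible in $H_1$ and links only the strands along $g_e$, which gives the last assertion.

(4) The cotangent space is the twisted homology $H_1(S,\text{gates};\g)$, on which $I$ is perfect by Lefschetz duality. Let $\partial_v$ be the boundary map at $v$. Pairing with $\partial_v$ is represented under $I$ by the boundary loop at $v$. Thus a vector $x$ in the kernel of the bracket is a sum of boundary loops, with coefficients of size $O(|\partial_vx|)$. The loop at $v$ with coefficient $\xi$ has boundary $(\Ad\Phi_v-1)\xi$. If every $\Phi_v$ is close to $1$, this forces $\partial_vx=0$ for all $v$, and hence $x=0$.
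\end{proof}

\section{Poles of skeins}\label{sec:poles}

In this section we prove Theorem \ref{thm:poles}. Take a pointed diagram with one gate and $H_1=H$. Write $\cM=\cM_1=\bigoplus_\lambda\cM_\lambda$ for the Peter--Weyl decomposition, where $\lambda$ runs over the dominant weights of $\GG^E$. Let $|\lambda|$ be the sum of the entries of $\lambda$, let $\|\lambda\|$ be the Euclidean norm, and put $D=E\dim G$. For both groups, the blocks with $|\lambda|\le d$ have total rank $O(d^D)$.

The networks on the arcs $g_e$ form a subalgebra of $A$ which maps isomorphically onto $\cM$. For $f\in\cM_\mu$, multiplication by $f$ sends $\cM_\lambda$ into the sum of the $\cM_{\lambda+\nu}$, where $\nu$ runs over the weights of $V_\mu$. Let $\partial_f$ be its component with $\nu=-\mu$. Then $\partial_f\partial_{f'}=\partial_{f*f'}$, where $f*f'$ is the component of $f\star f'$ in $\cM_{\mu+\mu'}$. These Cartan products span $\cM_{\mu+\mu'}$.

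\begin{lemma}\label{lem:surj}
There are subspaces $\cE_\mu\subset O(\GG^E)_\mu$ and $\epsilon>0$, with $\sum_{|\mu|\le d}\dim\cE_\mu\geq\epsilon d^D$, having the following property. If $f\in\cE_\mu\otimes\cO$ is not divisible by $\hbar$, then $\partial_f\colon\cM_{\lambda+\mu}\to\cM_\lambda$ is surjective for every dominant $\lambda$.
\end{lemma}

\begin{proof}
By Nakayama's lemma we may set $\hbar=0$. Under the Haar pairing, the transpose of $\partial_f$ is Cartan multiplication by $f$. The Cartan algebra embeds in the functions on the big cell, which form a domain tensored with an exterior algebra. So any element with nonzero body is a non-zero-divisor. The body of the degree $\mu$ part is $O(G^E)_\mu$, and we take $\cE_\mu$ to be an even lift of it.
\end{proof}

Let $\cY$ be the ring of Laurent polynomials over $\cK$ on the maximal torus of $G^E$, acting on $\cM_\lambda\otimes\cK$ by evaluation at $e^{\hbar(\lambda+\rho)}$. By \eqref{eq:loop}, the Weyl invariants in $\cY$ act through meridian loops, which are elements of $A$. Let $\sfc$ be the sum of the meridian loops colored by $V$. For some constants $\bar\sfc$ and $\kappa\neq0$,
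\begin{equation}\label{eq:casimir}
\sfc(\lambda)=\bar\sfc+\kappa\hbar^2\|\lambda+\rho\|^2+O(\hbar^3).
\end{equation}

\begin{lemma}\label{lem:shift}
There are a finite-dimensional subspace $\cV\subset A\otimes\cK$ containing $1$, finitely many $u_i\in\cY$, and elements $\Delta_\mu\in\cY$ such that:
\begin{enumerate}
\item the valuation of $\Delta_\mu(\lambda+\mu)$ is finite and independent of the dominant weight $\lambda$;
\item as operators, $\partial_f\Delta_\mu\sfc^j\in\sum_i\cV^{C(|\mu|+j)}u_i$ for all $f\in\cM_\mu$ and $j\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $\mu$ be fundamental. The operation $T\mapsto\sfc T-T\,\sfc(\cdot+\nu)$ preserves the span $A\cY$ and kills the component of $T$ that shifts weights by $\nu$. Apply it to multiplication by $f$, once for each weight $\nu\neq-\mu$ of $V_\mu$. This gives $\partial_f\Delta_\mu\in A\cY$, with
\[\Delta_\mu(\lambda+\mu)=\prod_{\nu\neq-\mu}\bigl(\sfc(\lambda)-\sfc(\lambda+\mu+\nu)\bigr).\]
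Each $\mu+\nu$ is a nonzero sum of positive roots. By \eqref{eq:casimir}, each factor has valuation exactly $2$ when $\lambda$ is dominant.

For general $\mu$, write $\mu$ as an ordered sum of fundamental weights and multiply these operators. Moving an element of $\cY$ past $\partial_f$ only shifts its argument. So the product lies in $A\cY$, with degree $O(|\mu|)$ in both factors. Finally, $\cY$ is a finite module over its Weyl invariants. If the $u_i$ are generators, an element of degree $d$ is a combination of them with invariant coefficients of degree $O(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poles}]
Elements of $\cV$ raise the Peter--Weyl degree in $\cM_2$ by a bounded amount, so $\dim(1\cdot\cV^{d})=O(d^D)$. Consider the operators $\partial_f\Delta_\mu\sfc^j$, with $|\mu|,j\le d$ and $f$ in a basis of $\cE_\mu$. There are at least $\epsilon d^{D+1}$ of them. Write each as $\sum_ia_iu_i$ using Lemma \ref{lem:shift}. For large $d$, some nontrivial linear combination has $1\cdot a_i=0$ in $\cM_2\otimes\cK$ for every $i$.

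Thus there are finitely many polynomials $f_\mu(T)\in\cE_\mu\otimes\cK[T]$, not all zero, such that
\begin{equation}\label{eq:rec}
\sum_\mu\Delta_\mu(\lambda)\,\bigl[\partial_{f_\mu(\sfc(\lambda))}x\bigr]=0\quad\text{in }\Sk_\GG(M),\qquad x\in\cM_\lambda.
\end{equation}
Choose an injective real linear function $\ell$ on the weight lattice which is positive on nonzero dominant weights. Let $\mu_0$ minimize $\ell$ among the $\mu$ with $f_\mu\neq0$.

Write $f_{\mu_0}(\bar\sfc+\hbar^2s)=\hbar^af(s)$, where $f\in\cE_{\mu_0}\otimes\cO[s]$ is not divisible by $\hbar$. By \eqref{eq:casimir}, $\hbar^{-a}f_{\mu_0}(\sfc(\lambda))$ is integral and not divisible by $\hbar$ for all but finitely many $\lambda$. Let $S_\lambda$ be the image of $\cM_\lambda$ in $\Sk_\GG(M)$. Then \eqref{eq:rec} and Lemmas \ref{lem:surj} and \ref{lem:shift}(1) give
\[S_\lambda\subset\hbar^{-C}\sum_{\mu\neq\mu_0,\ f_\mu\neq0}S_{\lambda+\mu_0-\mu}\]
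for all but finitely many $\lambda$. On the right, $\ell$ has dropped by at least a fixed positive amount. Induction gives $S_\lambda\subset\hbar^{-c_H|\lambda|}S_0$, where $S_0$ is generated by finitely many of the $S_\lambda$. A graph as in the theorem lies in the sum of the $\cM_\lambda$ with $|\lambda|\le j$.
\end{proof}

\section{Almost flat connections}\label{sec:flat}

\subsection{Fine Heegaard diagrams}
Triangulate $M$, and cut each tetrahedron into four cubes, one at each vertex. Orient the edges of this cubulation from the barycenter of a smaller simplex to that of a larger one. The cubes then have coordinates in $[0,1]^3$ which agree on common faces. Subdivide each cube into $k^3$ equal cubes.

Let $H_1$ be a neighborhood of the fine 1-skeleton. Take an $\alpha$-curve for each edge and a $\beta$-curve for each square, and put a point in each complementary region of their union. In each component of the complement of the $\alpha$-curves, surround all but one of the points by small additional $\alpha$-curves. Do the same for the $\beta$-curves. This is a pointed diagram.

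Finally, stabilize $l$ times next to each boundary circle of $S$, away from its gate. Each new handle adds two loops $a,b$ to both spines. The loop $a$ is an $\alpha$-curve with dual arc $b$, and $b$ is a $\beta$-curve with dual arc $a$. The handle multiplies $\Phi_v$ by a commutator $[a,b]$.

\begin{definition}
A constant is \textbf{uniform} if it is independent of $k$ and $l$. From now on $C$ denotes uniform constants, and $c$ denotes constants that may depend on $k$ and $l$.
\end{definition}

Before stabilization the diagram is assembled from finitely many local models, and stabilization does not change the old arcs. So the words expressing each spine in terms of the other have uniformly bounded length.

\begin{lemma}\label{lem:walls}
There is a finitely generated $\cO$-submodule $S_0\subset\Sk_\GG(M)$ with the following property. If $m_i\in O(L_i)$ are polynomials of total degree at most $d$ in the matrix entries of $g_e,h_e,\alpha_e,\beta_e$, then $[m_2\otimes m_1]\in\hbar^{-Cd/k}S_0$.
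\end{lemma}

\begin{proof}
The class is an $\cO$-linear combination of graphs in $H_1$ which cross the discs dual to the fine edges in at most $Cd$ strands colored by $V$. For $1\le s\le k$, the planes on which some coordinate equals $(s-\frac12)/k$ form a 2-complex $W_s$. It is isotopic to the dual 2-skeleton of the coarse cubulation. Each fine edge meets exactly one $W_s$, once, and $H_1$ misses the 1-skeleton of every $W_s$. So each graph meets some $W_s$ in at most $Cd/k$ strands. Apply Theorem \ref{thm:poles} to the complement of the coarse dual 1-skeleton. This averaging is the device of the Federer--Fleming deformation theorem.
\end{proof}

\subsection{The ring of almost flat connections}
Fix a large uniform integer $m$. It must exceed finitely many uniform degree bounds that appear below, none of which involves $m$. Bounds on pole orders are allowed to depend on $m$.

From here on, $X$ is the variety for $G$. Let $x$ range over the matrix entries of the $g_e$ and $h_e$, and let $y$ range over those of the $\alpha_e-1$ and $\beta_e-1$. Consider
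\[\Lambda^{\mathrm{alg}}=\C[t,\;t^2x,\;t^{-m}y]\subset O(X)[t^{\pm1}],\]
and let $o$ be the point at which all these generators vanish. A point near $o$ with $t\neq0$ is a connection with edge holonomies of size at most $|t|^{-2}$ and curvature of size at most $|t|^m$.

Let $\fX$ be the normalization of $\operatorname{Spec}\Lambda^{\mathrm{alg}}$. Let $\Lambda$ be the product of its completed local rings at the points over $o$, and put $R=\Lambda[1/t]$. An element of $t^{-a}\Lambda$ is said to have \textbf{pole order} at most $a$.

\begin{lemma}\label{lem:meanvalue}
\begin{enumerate}
\item The invariant vector fields on $X$, for either spine, raise pole order by at most $C$.
\item If $f\in R$ satisfies $\partial_tf=0$, and its derivatives along the invariant vector fields of one spine have pole order at most $a\geq0$, then $f$ has pole order at most $a+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
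(1) If $\xi$ is such a field, then $\xi x$ and $\xi y$ are polynomials of uniformly bounded degree. So $t^C\xi$ preserves $\Lambda^{\mathrm{alg}}$. It preserves the normalization by Seidenberg's theorem \cite{Sei}, and hence it preserves $\Lambda$.

(2) Since $\Lambda$ is normal, it suffices to work at the generic point of a component of $t=0$. Let $s$ be a local equation for it and $v$ the valuation, with $v(t)=1$. The derivation $s\partial_s$ does not lower $v$, and $v(s\partial_sf)=v(f)$ whenever $v(f)\neq0$. Expand $s\partial_s$ in terms of $\partial_t$ and the invariant fields. The coefficients of the latter are entries of matrices such as $g_e^{-1}s\partial_sg_e$, so they have valuation at least $-4$. Hence $v(f)\geq-a-4$.
\end{proof}

Give the odd coordinates \textbf{weight} $1$, and give $\hbar$ weight $2$.

\begin{definition}
A series $T=\sum_j\hbar^jT_j$ of differential operators on $R[\psi]$ is \textbf{tame} if it does not lower weight, is the identity in weight zero, and satisfies the following bound. For $f\in\Lambda$ and any monomial $\psi^I$, the weight $w$ part of $T(f\psi^I)$ has pole order at most $Cw$.
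\end{definition}

A composite of two tame operators is tame. By Lemmas \ref{lem:formulas} and \ref{lem:meanvalue}, the change of spine is tame, and the $\hbar^j$ terms of the product and of the actions raise pole order by at most $Cj$. Hence all these series converge $t$-adically once we set
\[\hbar=t^N,\]
where $N$ is an even integer larger than a uniform constant. We obtain an algebra $\hat A=(R,\star)$.

Let $\Lambda_i$ be the completion at $o$ of the image of $\Lambda^{\mathrm{alg}}$ in $O(L_i)[t^{\pm1}]$. Then $\hat\cM_i=\Lambda_i[1/t]$ is a module over $\hat A$. For $G'$ we adjoin the odd coordinates to obtain $\hat A'$ and $\hat\cM'_i$. A bilinear pairing with values in $\C((t))$ is \textbf{continuous} if it is continuous on $\Lambda_2\times\Lambda_1$ for the topologies defined by the maximal ideals, after adjoining the odd coordinates in the case of $G'$.

\begin{proposition}\label{prop:pairings}
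Suppose that $N$ exceeds a uniform constant and that $k$ is large in terms of $N$. Then $\Sk_G(M)^*\otimes_\cK\C((t))$ is the space of continuous $\hat A$-balanced pairings $\hat\cM_2\times\hat\cM_1\to\C((t))$. The same holds for $G'$.
\end{proposition}

\begin{proof}
We treat $G'$; for $G$, omit the odd variables. By Lemma \ref{lem:gluing} and density, it suffices to show that every balanced pairing on $\cM'_2\times\cM'_1$ is continuous. For this it is enough to bound its pole order on $\Gamma_2\times\Gamma_1$, where $\Gamma_i$ is generated by $t$, $tx$, $t^{-m-1}y$ and $t^{-m}\psi$, restricted to $L_i'$. Indeed, every generator of $\Lambda^{\mathrm{alg}}$ is $t$ times an element of $\Gamma_i$.

We induct on the total number $s$ of factors $t^{-m-1}y$. Let $s=0$, and consider monomials of total degree $d$ in the $tx$. Only finitely many monomials in $\psi$ exist. So by Lemma \ref{lem:walls}, the pairing has $t$-adic valuation at least $d-NCd/k-c$. This is bounded below once $k\geq NC$.

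For the inductive step, let $y$ be an entry of $\beta_e-1$, and let $y'\in A'$ be the same entry for $G'$. Modulo $\hbar$, the element $y'$ acts by zero on $\cM'_2$. On $\cM'_1$ it acts by $y+y''$, where $y''$ is at least quadratic in $\psi$ and has uniformly bounded degree. The balancing relation for $y'$ therefore reads
\[\langle m_2,y\,m_1\rangle=-\langle m_2,y''m_1\rangle+\sum_{j\geq1}\hbar^j\bigl(\langle D_jm_2,m_1\rangle+\langle m_2,D'_jm_1\rangle\bigr),\]
where $D_j,D'_j$ have order and degree at most $Cj$. The series lies in a free $\cO$-module of finite rank, so the pairing may be applied term by term.

Multiply the relation by $t^{-m-1}$. For large $m$, the element $t^{-m-1}y''$ lies in $\Gamma_1$ and involves no factor $t^{-m-1}y$. The operators $t^{Cj}D_j$ and $t^{Cj}D'_j$ preserve the $\Gamma_i$ and do not increase $s$. For large $N$, the right side is therefore covered by the inductive hypothesis, with the same bound. The entries of $\alpha_e-1$ are handled symmetrically.
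\end{proof}

\section{Morita equivalences near a handlebody}\label{sec:morita}

In this section and the next, $\hbar$ is again a formal variable independent of $t$. We work near $L_1$. Everything applies equally to $L_2$, using the other spine and right modules.

\subsection{Two rings of functions}
Put $p=(\log\alpha_e)_e$, and let $|g|\geq1$ be the largest norm of a matrix $g_e$. Say that a polynomial on $L_1$ has degree at most $d$ if it is $O(|g|^d)$. Fix a large uniform constant $C_0$, independent of $m$.

Let $\hat B_1$ be the ring of formal series $\sum_jb_j$, where $b_j$ is homogeneous of degree $j$ in $p$ and has coefficients of degree at most $C_0j+c$. We call $c$ an \textbf{offset} of the series. For a small $\delta>0$, which may depend on $k$ and $l$, put
\[N_1(\delta)=\{|p|\,|g|^{C_0}<\delta\}\subset X^\circ,\qquad N_1=N_1(\delta).\]
Let $B_1$ be the ring of holomorphic functions on $N_1$ which, for some $c$, are $O(|g|^c)$ on every $N_1(\delta')$ with $\delta'<\delta$. We will use the following facts.

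\begin{itemize}
\item By Cauchy's estimates, $B_1\subset\hat B_1$, and both rings are stable under the invariant vector fields.
\item Both rings have vanishing de Rham cohomology in degrees $1$ and $2$. The radial homotopy in $p$ reduces this to $L_1=G^E$, which is 2-connected.
\item For $m>2C_0$ there is a homomorphism $\hat B_1\to R$, under which a series with offset $c\geq0$ has pole order at most $2c$. Elements of $B_1$ define meromorphic germs on $\fX$.
\item The Poisson tensor, even and odd, is invertible over $B_1$, with uniform offset. Along $L_1$ it is block triangular with the invertible blocks given by Lemma \ref{lem:formulas}(3), and a geometric series inverts it nearby.
\end{itemize}

\subsection{Splittings}
Let $B$ be $B_1$, $\hat B_1$, $R$, or the holomorphic functions on an open subset of $X^\circ$. The star products extend to $A_B=B[[\hbar]]$ and $A'_B=B[\psi][[\hbar]]$. Let $\tilde A'_B$ be obtained from $A'_B$ by rescaling each odd coordinate by $\hbar^{-1/2}$. It is an $\cO$-algebra, and modulo $\hbar$ it is the Clifford algebra of the odd cotangent bundle, which has rank $4nE$. Let $\Cl=\End(\sS)$ be the standard Clifford algebra of that rank. We regard all of these as ungraded algebras.

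\begin{definition}
A \textbf{splitting} over $B$ is an isomorphism of $\cO$-algebras $\varphi\colon\tilde A'_B\to A_B\otimes\Cl$ which is given by differential operators and is $B$-linear modulo $\hbar$.
\end{definition}

\begin{lemma}\label{lem:splittings}
Let $B$ be $B_1$, $\hat B_1$, or the holomorphic functions on a ball in $X^\circ$.
\begin{enumerate}
\item Every orthonormal frame of the odd cotangent bundle is induced by a splitting.
\item Two splittings that agree modulo $\hbar$ differ by $\exp(\ad f)\Ad(w)$, with $f\in B$ and $w\equiv1$ modulo $\hbar$.
\item The center of $A_B\otimes\Cl$ is $\cO$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Matrix algebras are rigid, so the frame lifts to a copy of $\Cl$ in $\tilde A'_B$. Its commutant is a differential star product on $B$ with the same Poisson bracket as $A_B$. Two such products are equivalent when $H^2_{dR}=0$ \cite{GR}. The proof uses only the Hochschild--Kostant--Rosenberg theorem for polydifferential operators and the existence of primitives, so it applies to $B$.

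(2) After an inner automorphism, the difference fixes $\Cl$ and is an automorphism of $A_B$. Its first nontrivial term is $\hbar^j$ times a symplectic vector field, which has a Hamiltonian $f$ because $H^1_{dR}=0$. Remove it by $\exp(\ad f)$ if $j=1$ and by $\Ad(1+\hbar^{j-1}f)$ if $j>1$, and continue.

(3) This follows from nondegeneracy of the bracket.
\end{proof}

The function $e^f$ need not lie in $B$. To control such exponentials we use a first-order invariant. Let $\tr$ be the trace on $\Cl$, normalized by $\tr1=1$. For a splitting $\varphi$ and an even function $z$ on $X'$, define $\tau_\varphi(z)$ by
\[\tr\varphi(z)\equiv z|_X+\hbar\,\tau_\varphi(z)\pmod{\hbar^2}.\]
By Lemma \ref{lem:formulas}(2), this does not depend on the spine. By Lemma \ref{lem:formulas}(3), the product of two odd functions agrees to this order with half their commutator, so its image is traceless. Hence $\tau_\varphi(z)$ depends only on $z|_X$. The same lemma shows that $\tau_\varphi$ is a derivation. We regard it as a 1-form by means of the symplectic structure, with the sign chosen so that
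\begin{equation}\label{eq:tau}
\tau_{\Ad(u)\varphi}-\tau_\varphi=\frac{d\log\det u_0}{\dim\sS},\qquad u=u_0+\hbar u_1+\cdots.
\end{equation}
This formula follows by taking the trace of $\{u_0,z\}u_0^{-1}$. We call a 1-form with coefficients in $R$ \textbf{regular} if its pullback to $\fX$ has no pole along any component of $t=0$.

\subsection{The splitting defined by the handlebody}

\begin{proposition}\label{prop:penkov}
There is a splitting $\varphi_1$ over $\hat B_1$ with the following properties.
\begin{enumerate}
\item The action of $A'$ on $\cM'_1=\cM_1\otimes\sS$ is the pullback along $\varphi_1$ of the action of $A\otimes\Cl$.
\item The operators $\varphi_1^{\pm1}$ are tame, where in the target $\hbar^{1/2}$ times a Clifford generator has weight one.
\item The form $\tau_{\varphi_1}$ is regular.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cW$ be the algebra of $\hbar$-differential operators on $L_1$, completed along the zero section of $T^*L_1$. Using symmetrized products of left-invariant vector fields, we write its elements as series in $\hbar$ and a momentum variable. We identify this variable with $p$, choosing the trivialization and sign as in Lemma \ref{lem:formulas}(3).

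Consider the formula of Lemma \ref{lem:formulas}(1) for the action of $a\in A$. A connected diagram with $j$ edges, $i\geq1$ legs on $a$ and $s$ legs on the module has $j-s\geq i-1$. Hence $a$ acts by an element $\sigma(a)\in\cW$, and this diagram contributes to the symbol in order $\hbar^{j-s}$. The diagrams of order zero are trees with one leg on $a$, and their exponential translates the argument of $a$. Each further power of $\hbar$, whether it comes from a diagram or from reordering vector fields, adds at most two derivatives of $a$. Therefore
\[\sigma=\chi^*\circ\Bigl(1+\sum_{j\geq1}\hbar^jD_j\Bigr),\]
where $\chi$ is a formal map from $T^*L_1$ to $X$ and $D_j$ has order at most $2j$.

The variables $g_e$ enter the coefficients only through the conversion between left- and right-invariant fields, which costs a bounded degree for each leg. So for large $C_0$, the coefficients of $D_j$ lie in $\hat B_1$ with offset at most $Cj$. By Lemma \ref{lem:formulas}(3), $\chi$ is the identity on $L_1$ and on its normal bundle. Thus $\chi^*-1$ raises the order in $p$ without raising the offset. It follows that $\sigma$ is invertible over $\hat B_1$, and its inverse obeys the same bounds.

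The same argument for $G'$ gives $\sigma'$ and $\chi'$, with the offsets also allowed to grow linearly in the odd degree. A tree whose legs are all even has only even edges. Hence $\chi'$ restricts to $\chi$ on bodies.

Since $L_1'=L_1\times\C^{0|2nE}$, the algebra $\cW'$ is $\cW$ tensored with the algebra generated by the $\psi$ and $\hbar\partial_\psi$. Dividing these generators by $\hbar^{1/2}$ gives $\Cl$, acting on the exterior algebra $\sS$. Put
\[\varphi_1=(\sigma^{-1}\otimes1)\circ\sigma'.\]
Then (1) holds by construction. The substitution $((\chi^*)^{-1}\otimes1)\circ\chi'^*$ is the identity on the body. By Taylor's formula it is a differential operator, whose order and offset are bounded linearly in the odd degree. Together with the bounds on the $D_j$, this shows that $\varphi_1$ is a splitting and proves (2).

For (3), let $z$ be an entry in the symplectic block of $\alpha_e-1$. Modulo $\hbar^2$, it acts on $\cM'_1$ by $\hbar$ times an even invariant vector field. In the coordinates $g\exp\psi$, this field is the corresponding field on $G$ plus a traceless linear field in $\psi$. So $\tr\varphi_1(z)$ and $z|_X$ both annihilate $1\in\cM_1$ modulo $\hbar^2$, and $\tau_{\varphi_1}(z)$ vanishes on $L_1$.

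Thus the 1-form $\tau_{\varphi_1}$ pulls back to zero on $L_1$. It is a combination of terms $p\,g^{-1}dg$ and $dp$, with coefficients of uniform offset. On $\fX$, both $p$ and $dp$ are divisible by $t^{m-1}$. So the form is regular for large $m$.
\end{proof}

The splitting $\varphi_1$ is only formal in $p$. For the topological argument in the next section we need a holomorphic substitute, for which we require no tameness.

\begin{proposition}\label{prop:holomorphic}
There is a splitting $\varphi_1^h$ over $B_1$ such that $\tau_{\varphi^h_1}$ is regular and $\varphi_1^h=\Ad(w_1)\varphi_1$, where $w_1$ is a unit of $A_R\otimes\Cl$ with $\partial_tw_1=0$.
\end{proposition}

\begin{proof}
Take the orthonormal frame defined by $\varphi_1$ along $L_1$, extend it independently of $p$, and correct it by the inverse square root of its Gram matrix. For large $C_0$ this gives an orthonormal frame over $B_1$. It differs from the frame of $\varphi_1$ by an orthogonal matrix which has offset zero and equals $1$ on $L_1$. That matrix is implemented by the exponential of a quadratic Clifford element over $\hat B_1$, which has determinant one.

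By Lemma \ref{lem:splittings}, there is therefore a splitting $\varphi_1^h$ over $B_1$ with
\[\varphi_1^h=\exp(\ad f)\Ad(w)\varphi_1,\]
where $f$ and $w$ are defined over $\hat B_1$ and $\det w_0=1$. Any Taylor polynomial $f_{\le j}$ of $f$ lies in $B_1$, so we may replace $\varphi_1^h$ by $\exp(-\ad f_{\le j})\varphi_1^h$. This replaces $f$ by $f-f_{\le j}$ and leaves $w_0$ unchanged. For large $j$ we then have $f\in t\Lambda$. So the star exponential of $f$ is defined over $R$, and we let $w_1$ be its product with $w$. By \eqref{eq:tau}, $\tau_{\varphi^h_1}=\tau_{\varphi_1}+df$ is regular.
\end{proof}

\section{Comparing the two Morita equivalences}\label{sec:glue}

We now have splittings $\varphi_i$ and $\varphi_i^h$ for $i=1,2$. For $i=2$, the module in Proposition \ref{prop:penkov}(1) is $\cM'_2=\cM_2\otimes\sS^*$. The goal of this section is the following statement.

\begin{theorem}\label{thm:glue}
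For every $k$ and every sufficiently large $l$, there is a unit $u$ of $A_R\otimes\Cl$ with $\varphi_2=\Ad(u)\varphi_1$, such that the $\hbar^j$ coefficients of $u$ and $u^{-1}$ have pole order at most $Cj+c$.
\end{theorem}

It is essential here that the slope $C$ is uniform.

\subsection{The topological obstruction}
Let $U$ be the part $t\neq0$ of a small conical neighborhood, in $\fX$, of the points over $o$. It has finite homotopy type, and it maps to $N_1\cap N_2$. Each $N_i$ retracts onto the 2-connected space $L_i$. So a loop $\gamma$ in $U$ bounds a disc in $N_1$ and a disc in $N_2$, and these form a sphere $S_\gamma$ in $X^\circ$. Its homotopy class depends neither on the discs nor on the sizes of $U$ and the $N_i$.

\begin{lemma}\label{lem:spheres}
For fixed $k$ and large $l$, the group $H_1(U)$ is generated by loops $\gamma$ for which $S_\gamma$ is null-homotopic in $X^\circ$.
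\end{lemma}

\begin{proof}
Each stabilization multiplies the germ of $\fX$ by a smooth germ, with coordinates $t^{-m}(a-1)$ and $t^{-m}(b-1)$. So it does not change the homotopy type of $U$. It therefore suffices to take one loop $\gamma$ for $l=0$ and to show that $S_\gamma$ becomes null-homotopic after enough stabilizations.

\emph{Step 1: the sphere has zero area.} Let $\eta$ be the Cartan 3-form, normalized to have period one. By \cite[\S9]{AMM}, $X$ carries a 2-form $\omega$ with $d\omega=-\sum_v\Phi_v^*\eta$. It does not depend on the spine, and for either spine it is the form of a fusion product of doubles. The explicit formula for such a product shows that $\omega$ vanishes on $L_1$ and $L_2$, and that its coefficients on $N_1$ are $O(|g|^C)$, and likewise on $N_2$.

Choose a primitive $\zeta$ of $\eta$ on the ball around $1$. Then $\varpi=\omega+\sum_v\Phi_v^*\zeta$ is closed on $X^\circ$. Let $\lambda_i$ be its radial primitive on $N_i$. The coefficients of $\lambda_1$ are $O(|p|\,|g|^C)$, and similarly for $\lambda_2$.

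For large $m$, the closed form $\lambda_1-\lambda_2$ on $U$ therefore extends to a resolution of $\fX$ as a holomorphic form divisible by $t$. The resolved neighborhood retracts onto the fiber over $o$, on which $t=0$. Hence
\[\int_{S_\gamma}\varpi=\int_\gamma(\lambda_1-\lambda_2)=0.\]

\emph{Step 2: filling the sphere in $X$.} Since $\pi_2(X)=0$, the sphere bounds a map from a 3-ball $Q$ to $X$. Each $\Phi_v$ sends $\partial Q$ into the small ball, so it has a degree $d_v\in\pi_3(G)=\Z$. By Stokes' theorem and Step 1, $\sum_vd_v=0$.

Changing the filling by the generator of $\pi_3$ in the coordinate $\alpha_e$ adds $1$ to the degree at one end of $g_e$ and subtracts $1$ at the other. The graph formed by the $g_e$ is connected, so we can make every $d_v$ zero. Then $\Phi_v|_Q=s_vf_v$, where $s_v$ takes values in the small ball, $f_v=1$ on $\partial Q$, and $f_v$ is null-homotopic relative to $\partial Q$.

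\emph{Step 3: cancelling $f_v$.} Choose $a_1,a_2\in G$ with no common fixed vector in the adjoint representation. The map $(b_1,b_2)\mapsto[a_1,b_1][a_2,b_2]$ is a submersion at $(1,1)$, so it has a local section there. A null-homotopy expresses $f_v^{-1}$ as a finite product of maps that are close to $1$ and equal to $1$ on $\partial Q$. Hence
\[f_v^{-1}=\prod_i[a_i,b_i],\]
with constants $a_i\in G$ and maps $b_i\colon Q\to G$ equal to $1$ on $\partial Q$.

Use these as the holonomies on the new handles at $v$. The boundary holonomies become the $s_v$, so we obtain a map from $Q$ to the stabilized $X^\circ$. Its boundary is $S_\gamma$ with the constant values $(a_i,1)$ on the new handles. Moving the $a_i$ to $1$ does not change any $\Phi_v$, so this boundary is homotopic to $S_\gamma$ in $X^\circ$.
\end{proof}

\begin{proposition}\label{prop:inner}
For large $l$, there is a unit $u$ of $A_R\otimes\Cl$ with $\varphi_2=\Ad(u)\varphi_1$ and $\partial_tu=0$.
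\end{proposition}

\begin{proof}
Consider holomorphic splittings on open subsets of $X^\circ$, with conjugating units as morphisms. Automorphisms of a bundle of matrix algebras are locally inner. So by Lemma \ref{lem:splittings}, splittings exist locally, any two are locally conjugate, and the conjugating unit is unique up to $\cO^\times$. They therefore define a gerbe, with a class in $H^2(X^\circ;\cO^\times)$.

The splittings $\varphi_i^h$ trivialize this gerbe on the $N_i$. The units conjugating $\varphi_1^h$ to $\varphi_2^h$ form an $\cO^\times$-torsor on $N_1\cap N_2$, whose monodromy along $\gamma$ is the value of the class on $S_\gamma$. By Lemma \ref{lem:spheres}, the torsor has a section $u^h=\sum_j\hbar^ju_j^h$ over $U$. Locally it is pulled back from $X$, so $\partial_tu^h=0$.

We claim that each $u_j^h$ is meromorphic along $t=0$. By \eqref{eq:tau} and Proposition \ref{prop:holomorphic}, the form $d\log\det u^h_0$ is regular. So $\det u_0^h$ extends to a holomorphic unit. The automorphism $\Ad(u_0^h)$ is meromorphic. The $(\dim\sS)$-th power of any entry of $u_0^h$, divided by $\det u_0^h$, is a regular function of $\Ad(u_0^h)$. Hence $u_0^h$ and its inverse are meromorphic.

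For $j>0$, the recursion \eqref{eq:recursion} below, applied to $\varphi_2^h(\varphi_1^h)^{-1}$, shows inductively that $(u_0^h)^{-1}u_j^h$ has meromorphic differential. A single-valued function with meromorphic differential is meromorphic. This can be checked at smooth points of $t=0$, since $\fX$ is normal.

Thus $u^h$ is defined over $R$, and we take $u=w_2^{-1}\star u^h\star w_1$.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $u$ be as in Proposition \ref{prop:inner}, and put $\Psi=\varphi_2\varphi_1^{-1}=\Ad(u)$. Both $\Psi$ and $\Psi^{-1}$ are tame, by Proposition \ref{prop:penkov} and tameness of the change of spine. Let $z$ be a matrix entry of some $g_e$ or $\alpha_e$, and write $\Psi(z)=z+\sum_{s\geq1}\hbar^s\Psi_s(z)$. Tameness has two consequences.
\begin{enumerate}
\item[(a)] The element $\Psi_s(z)$ is a polynomial of degree at most $2s$ in the Clifford generators, with coefficients of pole order at most $Cs$.
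\item[(b)] Conjugation by $u_0^{\pm1}$ acts on the Clifford generators by a matrix of pole order at most $C$.
\end{enumerate}
Together with Lemma \ref{lem:meanvalue}(1), these show that $u_0^{-1}(\xi^I\Psi_s(z))u_0$ has pole order at most $C(s+|I|)$, for any monomial $\xi^I$ in the invariant vector fields.

Now expand the identity $u\star z=\Psi(z)\star u$. The coefficient of $\hbar$ gives
\[\{u_0,z\}=\Psi_1(z)u_0.\]
The inverse Poisson tensor has uniformly bounded pole order. Hence $u_0^{-1}\xi u_0$ has pole order at most $C$, for each invariant field $\xi$. By the Leibniz rule, $u_0^{-1}\xi^Iu_0$ has pole order at most $C|I|$.

Write $u_j=u_0v_j$, using the pointwise product, so that $v_0=1$. Take the coefficient of $\hbar^{j+1}$ and multiply it on the left by $u_0^{-1}$. The terms containing $u_{j+1}$ cancel, since $z$ is scalar. The terms containing $u_j$ give
\[u_0^{-1}\bigl(\{u_j,z\}-\Psi_1(z)u_j\bigr)=\{v_j,z\}.\]
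We obtain
\begin{equation}\label{eq:recursion}
\{v_j,z\}=\sum_{i<j}P_{j-i}(v_i).
\end{equation}
Here $P_s$ is a differential operator of order at most $2(s+1)$. Each of its coefficients is a sum of terms built from a derivative of $z$, or an element $u_0^{-1}(\xi^I\Psi_{s'}(z))u_0$, and an element $u_0^{-1}\xi^{I'}u_0$. The numbers $|I|$, $|I'|$ and $s'$ are all at most $2(s+1)$. So $P_s$ raises pole order by at most $Cs$.

Invert the Poisson tensor once more, and apply Lemma \ref{lem:meanvalue}(2) to each entry of $v_j$. This shows that the pole order of $v_j$ is at most the maximum, over $i<j$, of $C(j-i)$ plus the pole order of $v_i$. By induction it is at most $Cj$.

If $c$ is the pole order of $u_0$, then $u_j$ has pole order at most $Cj+c$. The same argument applied to $\Psi^{-1}$ bounds $u^{-1}$.
\end{proof}

\section{Applications to skein theory}\label{sec:apps}

\begin{proof}[Proof of Theorem \ref{thm:super}]
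We choose the parameters in the following order. First fix $C_0$ and $m$. Next choose an even integer $N$ which exceeds all the uniform slopes in Sections \ref{sec:flat}--\ref{sec:glue}. Then choose $k$ so that Proposition \ref{prop:pairings} holds for both $G$ and $G'$. Finally choose $l$ as in Theorem \ref{thm:glue}. The last two choices do not affect the earlier ones, because the constants involved are uniform.

Set $\hbar=t^N$. The series $\varphi_i^{\pm1}$ and $u^{\pm1}$ now converge. We obtain continuous isomorphisms
\[\varphi_1,\varphi_2\colon\hat A'\longrightarrow\hat A\otimes\Cl,\qquad\varphi_2=\Ad(u)\varphi_1.\]
At each order in $\hbar$, Proposition \ref{prop:penkov}(1) is an identity between differential operators, so it persists after completion. Thus $\hat A'$ acts on $\hat\cM'_1=\hat\cM_1\otimes\sS$ through $\varphi_1$, and on $\hat\cM'_2=\hat\cM_2\otimes\sS^*$ through $\varphi_2$.

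A continuous pairing $\langle m_2,m_1\rangle$ on these modules is therefore balanced over $\hat A'$ if and only if $\langle m_2,u^{-1}m_1\rangle$ is balanced over $\hat A\otimes\Cl$. Since $\Cl=\End(\sS)$, pairings of the latter kind are the same as continuous $\hat A$-balanced pairings on $\hat\cM_2\times\hat\cM_1$. By Proposition \ref{prop:pairings},
\[\Sk_{G'}(M)^*\otimes_\cK\C((t))\cong\Sk_G(M)^*\otimes_\cK\C((t)).\]
Both sides are finite-dimensional by Theorem \ref{thm:poles}, so the two skein modules have the same dimension.
\end{proof}

Theorem \ref{thm:main} follows from Theorem \ref{thm:super} and Proposition \ref{prop:BMW}. For Corollary \ref{cor:main} we need to compare isogenous groups. The following lemma is a simple instance of the one-form symmetry discussed in \cite{Jor}.

\begin{lemma}\label{lem:isogeny}
Let $\tilde G$ be a semisimple group and $Z$ a central subgroup. If $H_1(M;Z)=0$, then $\Sk_{\tilde G/Z}(M)\cong\Sk_{\tilde G}(M)$.
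\end{lemma}

\begin{proof}
Build $M$ from a genus $g$ handlebody $H$ by attaching $g$ two-handles and a ball. Representations of $\tilde G$ have degrees in the character group $Z^\vee$, and $\Sk_{\tilde G}(H)$ is graded by $H_1(H;Z^\vee)=(Z^\vee)^g$. Let $\bar S$ be its quotient by handle slides of strands of degree zero. Then $\bar S$ is still graded, and its degree zero part is $\Sk_{\tilde G/Z}(M)$.

For $W$ homogeneous, let $T_{i,W}$ be the operator on $\bar S$ which adds the $i$th attaching curve colored by $W$ and divides by the quantum dimension of $W$. If a strand has a color $W'$ of the same degree as $W$, then $W'\otimes W^*$ can be slid over the $i$th handle. Doing so shows that sliding the strand has the same effect as applying $T_{i,W}$.

Hence $T_{i,W}$ depends only on the degree of $W$. These operators define an action of $(Z^\vee)^g$ on $\bar S$, whose coinvariants are $\Sk_{\tilde G}(M)$. The action shifts degrees through the presentation matrix of $H_1(M)$, which is invertible on $(Z^\vee)^g$ by hypothesis. So the action is simply transitive on degrees, and the coinvariants are isomorphic to the degree zero part.
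\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:main} and Lemma \ref{lem:isogeny} with $Z=\Z/2$.

For part (2), Lemma \ref{lem:isogeny} shows that the dimension depends only on the Lie algebra. By the gluing formula of Lemma \ref{lem:gluing}, which holds for every semisimple group, the dimension is multiplicative over simple factors. Langlands duality fixes every simple type except $B_n$ and $C_n$, which it exchanges. For those types, Theorem \ref{thm:main} gives the required equality.
\end{proof}

\end{document}
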